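\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\title{On long time behavior of the multidimensional asymmetric exclusion process with deterministic initial data}
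\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that a finite range exclusion process with non-zero drift on $\Z^d$, $d\ge2$, converges in law to the Bernoulli measure $\nu_\rho$ from every configuration that has density $\rho$ on parabolic boxes. No translation invariance or product structure is assumed. More generally, under the basic coupling a strict inequality between the box densities of two configurations becomes a sitewise inequality, outside an event of stretched exponentially small probability. Conservation of local equilibrium for deterministic initial data follows as well.
\end{abstract}

\section{Introduction}
On the lattice $\Z^d$, $d\ge2$, we consider the exclusion process $\eta_t\in\{0,1\}^{\Z^d}$ with the generator
\begin{equation}\label{gen}
\sum_{x,y}p(y-x)\nabla_{xy},\qquad \nabla_{xy}f(\eta)=\eta(x)(1-\eta(y))\bigl(f(\eta^{xy})-f(\eta)\bigr),
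\end{equation}
where $\eta^{xy}$ is $\eta$ with the values at $x$ and $y$ exchanged. Here $p$ is a probability whose support is finite, does not contain $0$, and generates the group $\Z^d$. We assume that the drift $m=\sum_z zp(z)$ is not zero. The Bernoulli measures $\nu_\rho$, $0\le\rho\le1$, are invariant, and we ask which individual configurations are attracted to $\nu_\rho$. All processes will be realized together in the usual way (see \cite{Lig}).

\begin{definition}
A pair $(x,y)$ with $p(y-x)>0$ is called a bond. The bonds carry independent Poisson clocks of rates $p(y-x)$. In the \emph{basic coupling}, a ring at $(x,y)$ replaces the values $\eta(x)$, $\eta(y)$ by their minimum and their maximum, respectively, in all configurations at once.
\end{definition}

We denote by $x_\parallel$, $x_\perp$ the components of $x$ along $m$ and orthogonal to $m$, and set
$$
[x]=\max(|x_\parallel|^{1/2},|x_\perp|),\qquad B_r=\{x\in\Z^d:\ [x]\le r\}.
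$$
Thus $[x-y]$ is a metric, and $|B_r|\asymp r^{d+1}$ for large $r$. The average of $\eta$ over a finite set $A$ is denoted by $\av{\eta}_A$. Our principal statement is the following comparison property.

\begin{theorem}\label{thM}
There is $C_0=C_0(p)$, and for $0\le a<b\le1$ there are $\theta,c,C>0$, with the following property. Let $t>0$ and $0\le r,r'\le\theta\sqrt t$, and let the initial configurations $\eta,\eta'$ satisfy
\begin{equation}\label{hyp}
\av{\eta}_{x+B_r}\le a,\qquad \av{\eta'}_{x+B_{r'}}\ge b\qquad\mbox{for all } |x|\le C_0t .
\end{equation}
Then
$$
\Pb\bigl(\eta_t(x)\le\eta'_t(x)\ \mbox{ for all } |x|\le t\bigr)\ge1-C\exp(-ct^{1/6}).
$$
\end{theorem}

The order $\sqrt t$ of the width of the boxes cannot be increased. By Lemma~\ref{tail} below, the axis of an empty tube parallel to $m$ of radius much larger than $\sqrt t$ is still almost empty at time $t$, and boxes much wider than the tube do not detect it.

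\begin{corollary}\label{cor1}
Assume that for each $\theta>0$
\begin{equation}\label{dens}
\lim_{r\to\infty}\ \max_{|x|\le r^2}|\av{\eta}_{x+B_{\theta r}}-\rho|=0 .
\end{equation}
If $\xi_0$ has law $\nu_\rho$, then $\Pb(\eta_t(x)\ne\xi_t(x))\to0$ as $t\to\infty$ for every site $x$. In particular, the law of $\eta_t$ converges to $\nu_\rho$, and $\nu_\rho$ is the only invariant measure carried by configurations satisfying (\ref{dens}).
\end{corollary}

For $d=1$, convergence from a deterministic configuration with a density was established by Bahadoran and Mountford \cite{BM}, after the work \cite{And,Mou} on translation invariant initial laws. They deduced from it local equilibrium for non-product data. For symmetric $p$ the domains of attraction are described by duality \cite[Chapter VIII]{Lig}. For $d\ge2$ and $m\ne0$, the convergence results known to us start from product measures \cite{Rez,Lan} or from laws with full or partial translation invariance \cite{And,BP,BL}. Corollary~\ref{cor1} and Theorem~\ref{thLE} extend the two results of \cite{BM} to all dimensions. The difficulty is that spatial averages say nothing about a prescribed site, where discrepancies of vanishing density could accumulate.

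We follow the scheme by which Panov \cite{Pan} treated periodic entropy solutions of a degenerate parabolic equation. In that scheme, compensated compactness turns weak information on a large scale into strong information, the comparison principle cuts the solution off at given levels, and $L^1$-contraction preserves what has been gained. Proposition~\ref{pro1} is a quantitative version of this argument for particles. Its main error term is almost linear in the mass above the cut-off level, so it can be iterated down to the lattice scale. The other borrowed tools are credited in Section~\ref{ack}.

\section{Preliminaries}
We identify configurations with sets of occupied sites. Random initial data are independent of the clocks. A process is \emph{frozen on} $A$ if the sites of $A$ are kept occupied at all times. The basic coupling has the following standard properties.
\begin{itemize}
\item[(P1)] The process increases with its initial data and with its frozen set.
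\item[(P2)] For a common frozen set, $|\eta_t\setminus\eta'_t|$ does not increase. It is constant if nothing is frozen and $\eta'_0\subset\eta_0$.
\item[(P3)] There is $C_1$ such that for $R\ge C_1t$, with probability at least $1-Ce^{-cR}$, the state of a site up to time $t$ is determined by the data and clocks within Euclidean distance $R$.
\end{itemize}
We will also use the elementary inequality
\begin{equation}\label{log}
A\log(B/A)\le B-A-(\sqrt A-\sqrt B)^2 .
\end{equation}
The first lemma says that in equilibrium a perturbation spreads across the drift only diffusively.

\begin{lemma}\label{tail}
Let $\xi_0$ have law $\nu_a$, and let $\zeta_t$ start from $\xi_0$ and be frozen on $A$. If $[y-x]\ge r$ for all $y\in A$, then
$$
\Pb(\zeta_t(x)\ne\xi_t(x))\le C\exp(-cr/\sqrt{1+t}).
$$
The constants are uniform for $a$ in compact subsets of $(0,1)$.
\end{lemma}

\begin{proof}
We may assume that $r/\sqrt{1+t}$ is large. By (P3), frozen sites with $|(y-x)_\parallel|\ge r^2$ can be disregarded. By (P1) and translation invariance, it is then enough to take $A=\{|y_\perp|\ge r/2\}$ and to prove the bound at some site $x\notin A$.

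Fix constants $1\ll R_1\ll R_2\ll R$ depending only on $p$, and a large length $J$. For $1\le n\le n_0+1$, $n_0=\lfloor r/(4R)\rfloor$, let $\Lambda_n$ be the set of sites in the cylinder
$$
Z_n=\{|y_\perp|\le nR,\ |y_\parallel|\le J+nR\}.
$$
Let $\mu$ be the law of $\zeta$ at the current time, $\nu=\nu_a$, and let $f_n$ be the density of $\mu$ with respect to $\nu$ on $\Lambda_n$. We put
$$
H_n=\int f_n\log f_n\,d\nu,\qquad D_n=\sum_{x,y\in\Lambda_n}p(y-x)\int\Bigl(\sqrt{f_n(\eta^{xy})}-\sqrt{f_n(\eta)}\Bigr)^2d\nu .
$$
By convexity, $H_n$ and each term of $D_n$ increase with $n$.

\emph{Step 1.} Fix $2\le n\le n_0$ and write $\Lambda=\Lambda_n$, $f=f_n$. For $x\in\Lambda$, $y\notin\Lambda$, let $F_y$ be the density on $\Lambda\cup\{y\}$. Then $\kappa F_y\le f$, where $\kappa=\min(a,1-a)$. Denoting by $\eta^x$ the configuration flipped at $x$, we set
\begin{gather*}
\Theta=\log\frac{\max(f(\eta^x),\kappa F_y(\eta))}{f(\eta)},\qquad
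O_{xy}=\mu\bigl[\eta(x)(1-\eta(y))\Theta+\eta(x)-a\bigr],\\
I_{xy}=\mu\bigl[\eta(y)(1-\eta(x))\Theta-\eta(x)+a\bigr].
\end{gather*}
We have $\dot H_n=\sum p(y-x)\mu(\nabla_{xy}\log f)$. To the bonds inside $\Lambda$ we apply (\ref{log}). The resulting linear terms $\mu(\eta(y)-\eta(x))$ cancel except at the boundary, and we obtain
\begin{equation}\label{bal}
\dot H_n+\tfrac12D_n\le\sum_{x\in\Lambda,\,y\notin\Lambda}\bigl(p(y-x)O_{xy}+p(x-y)I_{xy}\bigr).
\end{equation}

\emph{Step 2.} Let $V$ be a Euclidean lattice ball of radius $R_2$ and $F$ the density on $\Lambda\cup V$. Let $d_V$ be the squared distance in $L^2(\nu)$ from $\sqrt F$ to its average over the permutations of $V$, and let $h_V=\int F\log(F/f)d\nu$. We claim that for $x,x'\in V\cap\Lambda$ and $y,y'\in V\setminus\Lambda$
\begin{equation}\label{loc}
|O_{xy}|\le C,\qquad |O_{xy}+I_{x'y'}|\le C\sqrt{d_V}\bigl(\sqrt{d_V}+\sqrt{h_V}\bigr).
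\end{equation}
Fix the configuration on $\Lambda\setminus V$. Its contributions to $O_{xy}$ and $I_{x'y'}$ are functions of the non-negative vector $\phi=\sqrt F$ indexed by $\{0,1\}^V$. They are homogeneous of degree two and have the following properties.
\begin{itemize}
\item They are Lipschitz on bounded sets, because $s^2\log s'$ is Lipschitz on bounded parts of the cone $0\le s\le\kappa^{-1/2}s'$.
\item Near $\phi=1$ the maximum in $\Theta$ equals its first entry, so they are smooth there. Their gradients vanish at $\phi=1$. Indeed, if $\psi_i$ is the mean of a variation of $F$ given $\eta(x)=i$, then the first variations of the logarithmic and linear terms are $\pm a(1-a)(\psi_1-\psi_0)$, with opposite signs.
\item Their sum $\Xi(\phi)$ vanishes if $\phi$ is symmetric. In this case we can take $x'=x$, $y'=y$. For $\eta(x)\ne\eta(y)$ we have $\kappa F_y(\eta)=\kappa F_y(\eta^{xy})\le f(\eta^x)$, so the logarithmic terms cancel under the exchange of $x$ and $y$.
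\end{itemize}
Let $s_1$ be the distance from $\phi$ to the symmetric vectors, and $s_2$ its distance to the vectors depending only on $V\cap\Lambda$. These two subspaces intersect in the constants, so $\phi$ is within $C(s_1+s_2)$ of a constant. Normalize $\phi$ to have norm one and join it to its symmetrization by a segment. On this segment $|\nabla\Xi|\le C(s_1+s_2)$, by the second property if $s_1+s_2$ is small and by the first otherwise. Hence $|\Xi(\phi)|\le Cs_1(s_1+s_2)$. We integrate over the configuration on $\Lambda\setminus V$. Since $\int s_1^2d\nu=d_V$ and $\int s_2^2d\nu\le\int(\sqrt F-\sqrt f)^2d\nu\le h_V$, we get (\ref{loc}).

\emph{Step 3.} For each site $x$ within distance $R_1$ of $\partial Z_n$, let $V_x$ be the ball of radius $R_2$ around $x$. Let $q(x)=O_{x'y'}$, where $x'\in\Lambda$ and $y'\notin\Lambda$ are nearest to $x$. We denote
$$
\cR=\sum_x\sqrt{d_{V_x}}\bigl(\sqrt{d_{V_x}}+\sqrt{h_{V_x}}\bigr).
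$$
By (\ref{loc}), the absolute differences of $q$ at neighboring sites add up to $O(\cR)$, and the right side of (\ref{bal}) is $\sum_zp(z)\Sigma_z+O(\cR)$, where
$$
\Sigma_z=\sum_xq(x)\bigl(1_\Lambda(x)-1_\Lambda(x+z)\bigr).
$$
A shift of the summation variable gives $\Sigma_{z+z'}=\Sigma_z+\Sigma_{z'}+O(\cR)$ for bounded $z,z'$. Thus $\sum_zp(z)\Sigma_z=\sum_im_i\Sigma_{\mathbf e_i}+O(\cR)$, where $\mathbf e_i$ is the standard basis. Interpolate $q$ multilinearly. Up to $O(\cR)$, the last sum is the flux of the vector field $qm$ out of the union of the unit cubes centered in $\Lambda$. By the divergence theorem, it differs by $O(\cR)$ from the flux out of $Z_n$. Since $m$ is tangent to the lateral surface, the latter flux is bounded by a constant $C_r$ independent of $J$. Therefore
\begin{equation}\label{bal2}
\dot H_n+\tfrac12D_n\le C\cR+C_r .
\end{equation}
A permutation of $V_x$ is a product of boundedly many exchanges along nearby bonds, so $\sum d_{V_x}\le C(D_{n+1}-D_{n-1})$. Conditional relative entropy is superadditive over disjoint sets, so $\sum h_{V_x}\le C(H_{n+1}-H_n)$. Both sums are also at most $CJr^{d-2}+C_r$.

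\emph{Step 4.} Let $\cH_n$, $\cG_n$, $\cD_n$ be the limits of $J^{-1}\sup_{[0,t]}H_n$, $J^{-1}\int_0^tH_n$, $J^{-1}\int_0^tD_n$ along a sequence $J\to\infty$. Since $H_n(0)=0$, (\ref{bal2}) and the Cauchy--Schwarz inequality give, with $\Delta_n=\cD_{n+1}-\cD_{n-1}$,
\begin{gather}
\cH_n+\cD_n\le C\Delta_n+C\sqrt{\Delta_n(\cG_{n+1}-\cG_n)},\label{it1}\\
\cD_n\le Ctr^{d-2},\qquad \cD_n^2\le Ctr^{d-2}\Delta_n .\label{it2}
\end{gather}
By (\ref{it2}), the numbers $y_n=\cD_n/(Ctr^{d-2})\le1$ satisfy $y_{n+1}\ge y_{n-1}+y_{n-1}^2$, whence $1/y_{n-1}\ge1/y_{n+1}+1/2$. So $y_n\le C/n_0$ for $n\le n_0/2$. As $t\le r^2$, we conclude that $\cH_n+\cD_n\le Cr^{d-1}$ for these $n$. Averaging (\ref{it1}) over $k<n\le k+W$ and using $\cG_n\le t\cH_n$, we find
$$
\cH_k+\cD_k\le C\sqrt{1+t}\;W^{-1}(\cH_{k+W+1}+\cD_{k+W+1}).
$$
We choose $W\asymp\sqrt{1+t}$ so that the factor is at most $1/2$, and iterate. This yields $\cH_k\le Cr^{d-1}\exp(-cr/\sqrt{1+t})$ for $k=\lfloor n_0/4\rfloor$. Since $|\Lambda_k|\ge cJr^{d-1}$, superadditivity and Pinsker's inequality provide a site $x\in\Lambda_k$ at which $\Pb(\zeta_t(x)\ne\xi_t(x))=\E\zeta_t(x)-a$ has the required bound.
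\end{proof}

In the rest of this section $\zeta_t$ is a process with laws $\mu_t$ on a large torus $\T=(\Z/L\Z)^d$. For random fields on $\T$ we write
$$
\av{X,Y}=|\T|^{-1}\E\sum_xX(x)Y(x),\qquad \av{X}=\av{X,1},\qquad \|X\|^2=\av{X,X}.
$$
Let $\ell$ divide $L$, and let $MX(x)$ be the average of $X$ over $x+[0,\ell)^d$. We fix $z_0\in\supp p$ and introduce the flux function $\varphi(u)=u(1-u)$ and the currents $j(x)=\zeta(x)(1-\zeta(x+z_0))$, $\tilde j(x)=j(x-z_0)$. Further,
\begin{gather*}
D(t)=|\T|^{-1}\sum_{x,y,\eta}p(y-x)\Bigl(\sqrt{\mu_t(\eta^{xy})}-\sqrt{\mu_t(\eta)}\Bigr)^2,\\
\omega(t)=\ell^{-1}+\ell^{2d}\sqrt{D(t)},\qquad \alpha_b(t)=\min\av{(\zeta_t-\xi)^+},
\end{gather*}
where the minimum is over all couplings of $\zeta_t$ with a configuration $\xi$ of law $\nu_b$. The function $\alpha_b(t)$ is non-increasing in $b$ and, by (P2), in $t$.

\begin{lemma}\label{ent}
We have $\int_0^\infty D\,dt\le2\log2$. If $\zeta_0\ge\xi$, where $\xi$ has law $\nu_b$ and $\av{\zeta_0-\xi}\le\delta\le1$, then $\int_0^\infty D\,dt\le4\delta\log(e/\delta)$. Moreover, at each time
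\begin{equation}\label{block}
\|Mj-\varphi(M\zeta)\|^2\le C\omega,\qquad -\ell^{-1}\le\alpha_b-\av{(M\zeta-b)^+}\le C\omega,
\end{equation}
and the first bound holds for $\tilde j$ too.
\end{lemma}

\begin{proof}
By (\ref{log}), the Shannon entropy per site increases at rate at least $D/2$, which gives the first statement. Let $\mathsf h$ be the binary entropy function and $\alpha=\av{\zeta_0-\xi}$. Since $\xi$ is determined by $\zeta_0$ and $\zeta_0-\xi$, the initial entropy per site is at least $\mathsf h(b)-\mathsf h(\alpha)$. The entropy per site never exceeds $\mathsf h(b+\alpha)\le\mathsf h(b)+\mathsf h(\alpha)$. As $\mathsf h(\alpha)\le\delta\log(e/\delta)$, the second statement follows.

Let $\vartheta_x$ be the total variation distance between $\mu_t$ and its symmetrization in the cube $x+[0,\ell)^d$. A permutation of the cube is a product of at most $\ell^d$ transpositions. Each of them is a product of exchanges along bonds within distance $C\ell$, no bond being used more than twice. Hence the average of $\vartheta_x$ over $\T$ is at most $C\ell^{2d}\sqrt D$. Under the symmetrized law the mean square of $Mj(x)-\varphi(M\zeta(x))$ is at most $C/\ell$. This proves the first bound in (\ref{block}).

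The lower bound for $\alpha_b$ follows from $(M\zeta-b)^+\le M(\zeta-\xi)^++|M\xi-b|$. For the upper bound, partition $\T$ into cubes and symmetrize them one at a time. Each step preserves the law outside the current cube and changes the whole law by at most $\vartheta_x$. It can therefore be realized by altering at most $\ell^d\vartheta_x$ sites on average. The final law can be coupled with $\nu_b$ so that the two configurations are ordered in every cube: one fills the cube in the same random order for both. It remains to average over the $\ell^d$ partitions.
\end{proof}

In particular, the time average of $\omega$ over any interval of length at least
$$
\sigma=\ell^{4d+2}
$$
does not exceed $C/\ell$.

Let $\tau_xX=X(\cdot+x)$, $Q=\sum_zp(z)(\tau_z-I)$, and $S=-(Q+Q^*)/2\ge0$. The next lemma expresses the conservation law $\dot\zeta\approx Q^*j$. By $\tr$ we denote the trace divided by $|\T|$.

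\begin{lemma}\label{cons}
For each continuous family $G_s$ of real convolution operators,
\begin{multline*}
\Bigl\|\int_0^tG_s(d\zeta_s-Q^*j_s\,ds)\Bigr\|\le C\Bigl(\int_0^t\tr(G_s^*SG_s)\,ds\Bigr)^{1/2}\\ +C\int_0^t\|G_s^*SG_s\|^{1/2}\sqrt{D(s)}\,ds .
\end{multline*}
The same is true with $-Q\tilde j$ in place of $Q^*j$.
\end{lemma}

\begin{proof}
A uniform random shift does not change the left side and does not increase $D$. So we assume that $\mu_s$ is translation invariant and estimate the value at the origin. Write $G_sX(0)=\sum g_s(x)X(x)$, $g_{s,z}(x)=g_s(x+z)-g_s(x)$, and
$$
\gamma_s^2=\sum_{x,z}p(z)g_{s,z}(x)^2=2\tr(G_s^*SG_s).
$$
The value in question is the sum of a martingale term, of variance at most $\int_0^t\gamma_s^2ds$, and of $X_0$, where
$$
X_s=\int_s^tW_r(\zeta_r)dr,\qquad W_s=\sum_{x,z}p(z)g_{s,z}(x)\zeta(x)\bigl(\zeta(x+z_0)-\zeta(x+z)\bigr).
$$
Let $h_s(\zeta_s)=\E(X_s\,|\,\zeta_s)$. We compute $\E X_s^2$ directly and also through the martingale of its conditional expectations:
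\begin{equation}\label{var}
\E X_s^2=2\int_s^t\mu_r(W_rh_r)dr=\mu_s(h_s^2)+\int_s^t\Gamma_r\,dr,
\end{equation}
where $\Gamma_r=\sum p(y-x)\mu_r((\nabla_{xy}h_r)^2)$.

For $y=x+z$ and $y'=x+z_0\ne y$,
$$
\zeta(x)(\zeta(y')-\zeta(y))=\zeta(y')(\zeta(x)-\zeta(y))-\zeta(y)(\zeta(x)-\zeta(y')).
$$
Consider $w=\zeta(y')(\zeta(x)-\zeta(y))$; the other term is treated in the same way. Let $w'$ be the conditional expectation of $w$ under $\mu_r$, given the events invariant under the exchange of $x$ and $y$. Then
$$
\mu_r(w'^2)\le\frac12\sum_\eta\frac{(\mu_r(\eta^{xy})-\mu_r(\eta))^2}{\mu_r(\eta^{xy})+\mu_r(\eta)}\le CD(r).
$$
The function $h_r+\nabla_{xy}h_r$ is the value of $h_r$ after a ring at $(x,y)$, so it is invariant under the exchange. Hence $|\mu_r((w-w')h_r)|^2\le\mu_r((\nabla_{xy}h_r)^2)$. In the sum of the terms with $w'$ we transfer the translations onto $h_r$. By Fourier decomposition,
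$$
\sum_zp(z)\,\mu_r\Bigl[\Bigl(\sum_xg_{r,z}(x)\,h_r\circ\tau_{-x}\Bigr)^2\Bigr]\le2\|G_r^*SG_r\|\,\mu_r(h_r^2).
$$
Altogether,
$$
|\mu_r(W_rh_r)|\le C\gamma_r\sqrt{\Gamma_r}+C\bigl(\|G_r^*SG_r\|\,D(r)\,\mu_r(h_r^2)\bigr)^{1/2}.
$$
Let $Z^2=\sup_s\E X_s^2$. By (\ref{var}), both $\mu_r(h_r^2)$ and $\int_0^t\Gamma_rdr$ are at most $Z^2$. The first equality in (\ref{var}) now bounds $Z^2$ by $Z$ times the right side of the asserted inequality.

The last statement follows by considering $1-\zeta_t$, which is an exclusion process with kernel $p(-\cdot)$.
\end{proof}

For $\lambda>0$ we set $K=K_\lambda=\lambda(\lambda-Q)^{-1}$. This is the convolution with a probability, and
\begin{equation}\label{res}
KQ=\lambda(K-I),\qquad \|KQ\|\le\lambda,\qquad \|KS\|\le\lambda,
\end{equation}
because the symbol of $-Q$ has non-negative real part, equal to the symbol of $S$.

\begin{lemma}\label{ker}
If $0\le Y\le1$ and $\av{Y}_{x+B_r}\le b$ for all $x$, then $K^*Y\le b+Cr\sqrt\lambda$. If $\lambda t\le1$, then $\|K^*\zeta_t-K^*\zeta_0\|\le C\sqrt{\lambda t}$.
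\end{lemma}

\begin{proof}
For the first statement it suffices to show that $\|(\tau_x-I)K\|\le C[x]\sqrt\lambda$ in the operator norm of $\ell^\infty$. Let $X_s$ be the random walk with generator $Q$. The number of its steps of each type is Poisson, and a unit shift changes this law by $O(s^{-1/2})$. So $\|(\tau_y-I)e^{sQ}\|\le C|y|/\sqrt s$, and $\|(\tau_y-I)K\|\le C|y|\sqrt\lambda$. Replacing $x$ by $-x$ if necessary, write $x_\parallel=sm$, $s\ge0$. Then
$$
\|K-e^{sQ}K\|\le2\min(1,\lambda s),\qquad \|e^{sQ}K-\tau_xK\|\le C\sqrt\lambda\,\E|X_s-x|,
$$
and both bounds are at most $C[x]\sqrt\lambda$. The second statement follows from Lemma~\ref{cons} with $G_s=K^*$, from (\ref{res}), and from $\int_0^t\sqrt D\,ds\le C\sqrt t$.
\end{proof}

\section{Main results}
Throughout this section $N\ge4$ is an integer and $\ep=N^{-1/16}$. We begin with the compensated compactness estimate on $\T$.

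\begin{proposition}\label{pro1}
Let $\eta_t$ be a process on $\T$ with $\alpha_b(0)\le\delta$, where $N/\ell\le\delta\le1$ and $0\le b\le1-3\ep$. Let $0\le t_0<\dots<t_{N^2}$, $t_{i+1}-t_i\ge2\sigma$, and $\lambda_i=N^{1/4}/(t_{i+1}-t_i)$. Then
$$
\alpha_{b+3\ep}(t_{N^2})\le CN^{-1/8}\delta\log(e/\delta)+\ep^{-1}\max_{i<N^2}\ \sup_{s\le t_i+\sigma}\av{(K_{\lambda_i}^*M\eta_s-b)^+}.
$$
\end{proposition}

\begin{proof}
We put $a=b+\ep$, $\delta'=\delta\log(e/\delta)$, $u=M\eta_t$. The level $k$ takes the three values $a$, $a+\ep$, $a+2\ep$.

Divide the intervals $[t_i,t_{i+1}]$ into $N$ consecutive groups of $N$. On one group, starting at a time $t_*$, the function $\sum_k\alpha_k$ decreases by at most $3\delta/N$. For each $k$ couple $\eta_{t_*}$ optimally with a configuration $\xi^k$ of law $\nu_k$. Let $\xi^k_t$ and $\zeta^k_t$, $t\ge t_*$, start from $\xi^k$ and $\eta_{t_*}\vee\xi^k$. Then $M\zeta_t^k\ge u\vee M\xi_t^k$ and $\av{\zeta_t^k}=k+\alpha_k(t_*)$. In view of (\ref{block}), on the chosen group
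\begin{equation}\label{cut}
\|M\zeta^k_t-u\vee k\|^2\le\av{|M\zeta^k_t-u\vee k|}\le C(\delta/N+\omega(t)),
\end{equation}
where $\omega$ refers to $\eta_t$. Thus each cut-off of $u$ is close to the density of an exclusion process.

By Lemma~\ref{ent}, the group contains an interval $[t_i,t_{i+1}]$ on which $\int D\,dt\le12\delta'/N$ for each of the processes $\zeta^k$. Let $h$ be its length, $\lambda=\lambda_i$, and choose $s\in[t_i,t_i+\sigma]$ with $\omega(s)\le C/\ell$. On $[s,t_{i+1}]$ we define $v^k$ by
$$
\dot v^k=Q^*Mj^k+S(M\zeta^k-v^k),\qquad v^k(s)=M\zeta^k_s,
$$
where $j^k$ is the current $j$ of $\zeta^k$. For $k=a+2\ep$ we use $-Q$ instead of $Q^*$, and $j^k$ then denotes the current $\tilde j$. By Duhamel's formula and Lemma~\ref{cons} with $G_r=e^{-(t-r)S}M$,
$$
\|M\zeta_t^k-v^k(t)\|\le C\ell^{-d/2}+C\int_s^t\sqrt{D(r)/(t-r)}\,dr .
$$
We denote
$$
\Delta(t)^2=\frac\delta N+\omega(t)+\sum_k\bigl(\|M\zeta^k-v^k\|^2+\|Mj^k-\varphi(M\zeta^k)\|^2\bigr),\qquad \Psi=\sqrt\delta\,\Delta+\Delta^2 .
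$$
Young's convolution inequality and (\ref{block}) give
\begin{equation}\label{err}
\int_s^{t_{i+1}}\Delta^2dt\le Ch\delta'/N,\qquad \int_s^{t_{i+1}}\Psi\,dt\le Ch\delta'N^{-1/2}.
\end{equation}

Now we introduce two entropy pairs,
\begin{align*}
u_1&=(u-a-2\ep)^+,& f_1&=\varphi(u\vee(a+2\ep))-\varphi(a+2\ep),\\
u_2&=u\vee(a+\ep)-u\vee a,& f_2&=\varphi(u\vee(a+\ep))-\varphi(u\vee a).
\end{align*}
Clearly $u_1,u_2\ge0$ and $u_1f_2=u_2f_1=0$. By concavity, $f_1\le\varphi'(a+2\ep)u_1$ and $f_2\ge\varphi'(a+\ep)u_2$. Since $K$ preserves positivity,
\begin{equation}\label{tartar}
\av{(I-K)f_1,u_2}-\av{u_1,(I-K^*)f_2}=\av{Ku_1,f_2}-\av{Kf_1,u_2}\ge2\ep\av{Ku_1,u_2}.
\end{equation}
Let $v_1=v^{a+2\ep}-a-2\ep$, $v_2=v^{a+\ep}-v^a$, and $\Phi=\av{Kv_1,v_2}$. By (\ref{res}) and (\ref{cut}), the fields
$$
v_1-u_1,\quad v_2-u_2,\quad \lambda^{-1}K\dot v_1-(I-K)f_1,\quad \lambda^{-1}K^*\dot v_2+(I-K^*)f_2
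$$
have norms at most $C\Delta$. The fields $u_1$, $f_1$, $u_2-\ep$ and $f_2-\varphi(a+\ep)+\varphi(a)$ are bounded in modulus by $(u-a)^+$, and $\|(u-a)^+\|^2\le2\delta$. Finally, $\av{v_1}$ is constant, and $|\av{v_1-u_1}|\le C\Delta^2$ by (\ref{cut}). Writing $\Phi=\av{Kv_1,v_2-\ep}+\ep\av{v_1}$ and using (\ref{tartar}), we obtain
$$
|\Phi-\av{Ku_1,u_2}|\le C\Psi,\qquad \dot\Phi\ge2\ep\lambda\Phi-C\lambda\Psi .
$$
At time $s$ the first difference is at most $C\delta N^{-1/2}$, because only (\ref{cut}) enters. By (\ref{err}), there is a time $t\ge s+h/4$ at which $\Phi(t)\le C\delta'$. Integrating the differential inequality, we find that at time $s$
$$
\av{Ku_1,u_2}\le C\delta'e^{-\ep N^{1/4}/2}+C\lambda h\delta'N^{-1/2}\le C\delta'N^{-1/4}.
$$
On the other hand, $u_2\ge\ep(a-u)$, so $K^*u_2\ge\ep^2-\ep(K^*u-b)^+$ and
$$
\av{Ku_1,u_2}\ge\ep^2\av{u_1}-\ep\av{(K^*u-b)^+}.
$$
Since $\alpha_{b+3\ep}(t_{N^2})\le\alpha_{b+3\ep}(s)\le\av{u_1(s)}+C/\ell$, the assertion follows.
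\end{proof}

To use the Markov property we need an analogue of $\alpha_b$ for a single configuration. To a large scale $r$ we attach $\ell=\ell(r)=\lfloor r^{1/(4d+4)}\rfloor$ and the cell $U=[0,\ell\sigma)^d\cap\Z^d$, whose side is at most $r/\ell$. For $\chi\in\{0,1\}^U$, let $\beta_b(\chi)$ be the value $\alpha_b(\sigma)$ for the process started from $\chi$ on $U$, regarded as a torus. The \emph{excess} of a configuration $\eta$ is
$$
\cE_{r,b}(\eta)=|B_r|^{-1}\sum_{x\in B_r}\beta_b(\tau_x\eta|_U).
$$
It depends only on the sites of $B_{2r}$. We have
\begin{equation}\label{beta}
\av{\chi}_U-b\le\beta_b(\chi)\le\beta_b(\chi')+|U|^{-1}|\chi\setminus\chi'|,\qquad \int\beta_b\,d\nu_b\le C/\ell .
\end{equation}
The first two inequalities follow from conservation of mass and (P2). For the last one, bound $\beta_b(\chi)$ by the time average of $\av{(M\chi_t-b)^+}+C\omega(t)$ over $[0,\sigma]$, and integrate with respect to the invariant measure $\nu_b$.

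Let $\eta$ be deterministic, and let $\bar\eta_t\ge\eta_t$ start from $\eta$ and be frozen outside $B_{r/2}$. By (P2) and (\ref{beta}), one additional ring changes $|B_{r/8}|\,\cE_{r/8,b}(\bar\eta_t)$ by at most $2$. The relevant clocks have total rate at most $C|B_r|$. Bernstein's inequality for the martingale of conditional expectations thus gives, for $t\le r^2$ and $0<y\le1$,
\begin{equation}\label{conc}
\Pb\bigl(\cE_{r/8,b}(\eta_t)\ge\E\,\cE_{r/8,b}(\bar\eta_t)+y\bigr)\le\exp(-cy^2r^{d-1}).
\end{equation}

The next lemma transfers estimates from the torus to a single box. Let $\xi_0\le\zeta_0$ be random configurations on $B_{r/2}$ such that $\xi_0$ has law $\nu_a$ and $|\zeta_0\setminus\xi_0|\le\delta|B_r|$ almost surely. Let $\bar\zeta_t$ start from $\zeta_0$ and be frozen outside $B_{r/2}$. On a large torus we choose a maximal family of disjoint boxes $x_i+B_r$; they cover a fixed fraction of it. We put independent copies of $(\xi_0,\zeta_0)$ in the boxes $x_i+B_{r/2}$, and complete both components by the same independent sample of $\nu_a$. The resulting processes are denoted by $\hat\xi_t\le\hat\zeta_t$, and $\hat\alpha_b$ refers to $\hat\zeta_t$.

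\begin{lemma}\label{local}
Let $r$ be large, $r\ge N^2$ and $t\le r^2N^{-4}$. Then for every $b\in[0,1]$
$$
\E\,\cE_{r/8,b}(\bar\zeta_t)\le C\Bigl(\limsup_{L\to\infty}\hat\alpha_b(t)+\delta/N+e^{-cN}+1/\ell\Bigr).
$$
Besides, for large $L$ we have $\hat\zeta_t=\hat\xi_t+Y+Y'$, where the configuration $Y$ has at most $C\delta|B_r|$ particles in each translate of $B_r$, $Y'\ge0$, and $\av{Y'}\le Ce^{-cN}$. The constants are uniform for $a$ in compact subsets of $(0,1)$.
\end{lemma}

\begin{proof}
Extend $\xi_0$ and $\zeta_0$ to $\Z^d$ by the same independent sample of $\nu_a$, and let $\xi_t,\zeta_t$ be the unfrozen processes. Divide $B_{r/2}\setminus B_{r/4}$ into $N$ shells of thickness $r/(4N)$. One of them, $B_{r_2}\setminus B_{r_1}$, contains on average at most $\delta|B_r|/N$ points of $\zeta_0\setminus\xi_0$. Let $A=(\zeta_0\setminus\xi_0)\cap B_{r_1}$. We consider three processes:
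\begin{itemize}
\item $\zeta^1$ starts from $\xi_0\cup A$ and is not frozen;
\item $\zeta^2$ starts from $\xi_0$ and is frozen outside $B_{r_2}$;
\item $\zeta^3$ starts from $\xi_0\cup A$ and is frozen outside $B_{r_2}$.
\end{itemize}
By (P1) and (P2), $\E|\bar\zeta_t\setminus\zeta^3_t|\le\delta|B_r|/N$. Moreover, $\zeta^3_t\supset\zeta^1_t\cup\zeta^2_t$ and $|\zeta^3_t\setminus\zeta^2_t|\le|A|=|\zeta^1_t\setminus\xi_t|$. Therefore
$$
|\zeta^3_t\setminus(\zeta^1_t\cup\zeta^2_t)|\le|(\zeta^1_t\cap\zeta^2_t)\setminus\xi_t| .
$$
Every site is at distance at least $r/(8N)$, in the metric $[\cdot]$, either from $B_{r_1}$ or from the complement of $B_{r_2}$. Summing the bounds of Lemma~\ref{tail} over the sites, we see that the right side has expectation at most $Ce^{-cN}|B_r|$. The same is true for $|(\zeta_t^2\setminus\xi_t)\cap B_{r/4}|$ and for $|(\zeta_t\setminus\xi_t)\setminus B_r|$. Since $\zeta^1_t\le\zeta_t$, it follows from (\ref{beta}) that
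$$
\E\,\cE_{r/8,b}(\bar\zeta_t)\le\E\,\cE_{r/8,b}(\zeta_t)+C(\delta/N+e^{-cN}).
$$

On the torus, let $\hat\zeta^i_t\le\hat\zeta_t$ start from $\hat\xi_0$ together with the extra particles of the $i$-th copy only. By (P3), the law of $(\hat\xi_t,\hat\zeta_t^i)$ in $x_i+B_r$ tends to that of $(\xi_t,\zeta_t)$ in $B_r$ as $L\to\infty$, uniformly for bounded $t$. By (\ref{beta}), the average of $\E\beta_b(\tau_x\hat\zeta_t|_U)$ over the torus, with the cell of scale $r/8$, is at most $\hat\alpha_b(t)+C/\ell$. Summation over $i$ gives the first statement. For the second, take
$$
Y=\bigcup_i\,(\hat\zeta^i_t\setminus\hat\xi_t)\cap(x_i+B_r).
$$
By conservation of mass, $|Y'|=\sum_i|(\hat\zeta^i_t\setminus\hat\xi_t)\setminus(x_i+B_r)|$, and these terms have just been estimated.
\end{proof}

We apply Proposition~\ref{pro1} twice. First, a bound on box densities makes the excess small.

\begin{proposition}\label{pro2}
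Let $g,\delta\in(0,1)$ and $0\le b\le1-g$. For each sufficiently large $N$ there is $\theta>0$ such that the following holds for all large $r$. If $r'\le\theta r$ and $\av{\eta}_{x+B_{r'}}\le b$ for all $x$, then
$$
\Pb\bigl(\cE_{r/8,b+g}(\eta_T)>\delta\bigr)\le e^{-\sqrt r},\qquad T=r^2N^{-4}.
$$
\end{proposition}

\begin{proof}
We use Lemma~\ref{local} with $a=g/2$, $\zeta_0=\xi_0\vee\eta$, and with $1$ in place of $\delta$. Then $\hat\zeta_0\le\hat\xi_0+Y_0$, where $Y_0$ consists of the copies of $\eta\cap B_{r/2}$. If $\theta\le1/4$, a translate of $B_{r'}$ meets at most one copy, so $Y_0$ has density at most $b$ in it.

Take $t_i=TN^{2(i-N^2)}$. For large $r$ we have $t_0\ge\sigma$, and hence $\lambda_i(t_i+\sigma)\le1/N$. By both parts of Lemma~\ref{ker}, for $s\le t_i+\sigma$
$$
\av{(K_{\lambda_i}^*M\hat\zeta_s-b-a)^+}\le CN^{-1/2}+C\theta r\sqrt{\lambda_0}+1/\ell .
$$
The number $r\sqrt{\lambda_0}$ depends only on $N$, so the right side is at most $CN^{-1/2}$ for small $\theta$ and large $r$. If $3\ep\le g/2$, Proposition~\ref{pro1} at the level $b+a$ gives $\hat\alpha_{b+g}(T)\le CN^{-1/8}$. By Lemma~\ref{local}, $\E\,\cE_{r/8,b+g}(\bar\eta_T)\le\delta/2$ when $N$ is large. It remains to apply (\ref{conc}).
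\end{proof}

Second, a small excess improves on a smaller box at the price of a slightly higher level.

\begin{proposition}\label{pro3}
For each $g\in(0,1/2)$ there is $\delta_0>0$ with the following property. Let $g\le b\le1-g$, $\ell(r)^{-1/2}\le\delta\le\delta_0$, $N=\lfloor\delta^{-1/(4d+5)}\rfloor$, and $T=r^2N^{-4}$. If $\cE_{r,b}(\eta)\le\delta$, then
$$
\Pb\bigl(\cE_{r/8,b+4\ep}(\eta_t)>\delta/2\bigr)\le e^{-\sqrt r}\qquad\mbox{for } T/2\le t\le T.
$$
\end{proposition}

\begin{proof}
For small $\delta_0$ the numbers $N$ and $r$ are large. By averaging, there is a partition of $\Z^d$ into translates of $U$ such that the sum of $|U|\beta_b$ over the cells meeting $B_{r/2}$ is at most $\delta|B_r|$. In each of these cells we run the torus process from $\eta$ up to time $\sigma$. We use the true clocks on the internal bonds and new independent clocks on the bonds that wrap around.

Discrepancies with $\bar\eta$ in $B_{r/2}$ are created only by rings at the boundaries of the cells and of $B_{r/2}$. Their expected number at time $\sigma$ is therefore at most $C|B_r|/\ell$. We couple the final states of the cells with $\nu_b$, optimally and independently. The number of surplus particles has mean at most $\delta|B_r|$ and standard deviation at most $C\sqrt{|U||B_r|}\le C|B_r|/\ell$. We delete those beyond the first $\lfloor\delta|B_r|\rfloor$. This produces a pair $(\xi_0,\zeta_0)$ as in Lemma~\ref{local}, with $a=b$, which is independent of the clocks after time $\sigma$ and satisfies
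\begin{equation}\label{start}
\E|(\bar\eta_\sigma\setminus\zeta_0)\cap B_{r/2}|\le C|B_r|/\ell .
\end{equation}

Take $t_i=iT/(4N^2)$, so that $\lambda_i=\lambda=4N^{25/4}r^{-2}$. The conditions $t_{i+1}-t_i\ge2\sigma$ and $N/\ell\le\delta$ hold because $\sigma\le r$ and $1/\ell\le\delta^2$. The configuration $Y$ from Lemma~\ref{local} has density at most $C\delta N^{4d+4}\le C/N$ in each translate of $B_{r/N^4}$. By Lemma~\ref{ker}, $K_\lambda^*Y\le C/N+CN^{-7/8}\le\ep$. Hence for $s\le T$
$$
\av{(K_\lambda^*M\hat\zeta_s-b-\ep)^+}\le1/\ell+Ce^{-cN}.
$$
We apply Proposition~\ref{pro1} at the level $b+\ep$, then Lemma~\ref{local} at the time $t-\sigma\ge T/4$, and finally (\ref{start}) and (P2). The result is
$$
\E\,\cE_{r/8,b+4\ep}(\bar\eta_t)\le CN^{-1/8}\delta\log(e/\delta)+CN^{1/16}(\delta^2+e^{-cN}).
$$
This is at most $\delta/4$ if $\delta_0$ is small. Now (\ref{conc}) with $y=\delta/4$ yields the assertion, since $\delta^2r^{d-1}\ge r/\ell$.
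\end{proof}

These two propositions allow us to descend from the scale $\sqrt t$ to the lattice scale.

\begin{proof}[Proof of Theorem~\ref{thM}]
We take $C_0=2C_1+4$ and $\theta\le1$, and assume that $t$ is large. By (P3), we may set $\eta=0$, $\eta'=1$ for $|x|>C_0t/2$. Then (\ref{hyp}) holds for all $x$, and there are at most $Ct^d$ positive discrepancies, that is, sites where $\eta>\eta'$.

We label the positive discrepancies. A label follows its discrepancy, and dies when a ring joins it to a negative one. When a ring joins two positive discrepancies, we exchange their labels. Thus a label makes bounded jumps at rate at most $2$. It is enough to show that a given label survives until time $t$ with probability at most $C\exp(-ct^{1/6})$.

Put $g=(b-a)/8$ and $r_k=8^k$, and define $k_1$ by $r_{k_1+1}\le\sqrt t<r_{k_1+2}$. For $k_0\le k\le k_1$ let
\begin{gather*}
\delta_k=\max\bigl(2^{k-k_1}\delta_*,\ \ell(r_k)^{-1/2}\bigr),\qquad N_k=\lfloor\delta_k^{-1/(4d+5)}\rfloor,\\
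T_k=r_k^2N_k^{-4},\qquad g_k=g+4\sum_{k<i\le k_1}N_i^{-1/16}.
\end{gather*}
Note that $\delta_{k-1}\ge\delta_k/2$. We choose $\delta_*$ small and $k_0$ large, independently of $t$, so that $\delta_k\le\min(\delta_0,g)$, $g_k\le2g$, $T_k\ge1$ and $T_{k-1}\le T_k/60$. We say that a pair of configurations $(\eta,\eta')$ is $k$-good at $y$ if
$$
\cE_{r_k,a+g_k}(\tau_y\eta)\le\delta_k,\qquad \cE_{r_k,1-b+g_k}(1-\tau_y\eta')\le\delta_k,
$$
where the second excess refers to the kernel $p(-\cdot)$. Consider a label at a site $x$ of a pair that is $k$-good at all $y$ with $|y-x|\le r_k^3$. Let $q_k$ be the supremum, over all such situations, of the probability that the label survives for time $2T_k$.

We first show that $q_{k_0}\le1-c_0$, with $c_0>0$ independent of $t$. Write $r=r_{k_0}$. By the first inequality in (\ref{beta}), a pair that is $k_0$-good at $y$ has a negative discrepancy in $y+B_{2r}$. Take $y=x+n\sum_{z\in\supp p}z$, where the integer $n$ is a large constant multiple of $r^2$. Then $|y-x|\le r^3$, and every site of $y+B_{2r}$ is the end of a directed self-avoiding path $x=x_0,\dots,x_l$ of bonds with $l\le Cr^2$. We choose such a path ending at a negative discrepancy.

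Let $i\ge1$ be the first index for which $x_i$ is not occupied in both configurations. Rings at $(x_{i-1},x_i),\dots,(x_1,x_2)$ bring the state of $x_i$ to $x_1$. A ring at $(x_0,x_1)$ then either kills the label, or moves it to $x_1$ with the negative discrepancy still at $x_l$. Hence some sequence of at most $l^2$ rings kills the label. With probability at least $c_0$, exactly these rings, and no others touching the path, occur in unit time.

Now let $k>k_0$, and consider the times $s_i=T_k/2+2iT_{k-1}$, $0\le i\le16$. For $i\le15$ they belong to $[T_k/2,T_k]$. By Proposition~\ref{pro3} and a union bound, at such a time the pair is $(k-1)$-good at all $y$ with $|y-x|\le r_k^3$, and the label has moved by at most $r_k^3/2$, outside an event of probability
$$
Cr_k^{3d}e^{-\sqrt{r_k}}\le\pi_k\doteq\exp(-2^k).
$$
If $P_i$ is the probability of survival until $s_i$, the Markov property gives $P_{i+1}\le P_i-(1-q_{k-1})(P_i-\pi_k)$. Consequently,
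\begin{equation}\label{rec}
q_k\le\pi_k+(1-\pi_k)q_{k-1}^{16}.
\end{equation}
As long as $q_{k-1}\ge1/2$, this implies $1-q_k\ge\frac43(1-q_{k-1})$. So $q_k\le1/2$ after a number of steps bounded independently of $t$. From that point on, (\ref{rec}) gives by induction $q_k\le\exp(-c2^k)$. In particular, $q_{k_1}\le\exp(-ct^{1/6})$.

Finally, we apply Proposition~\ref{pro2}, with $r=r_{k_1+1}$ and $\delta=\delta_*$, to the translates of $\eta$ and $1-\eta'$. This determines $\theta$. Outside an event of probability $Cr^{3d}e^{-\sqrt r}$, at the time $T\le t/2$ the pair is $k_1$-good at all sites within distance $r_{k_1}^3$ of the label, if the label is still alive. Since $2T_{k_1}\le t/2$, the label survives until $t$ with probability at most $q_{k_1}+Cr^{3d}e^{-\sqrt r}$. This is the required bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
For $\gamma>0$, let $\xi_0^-\le\xi_0\le\xi_0^+$ have Bernoulli laws with the densities $\rho\mp\gamma$, truncated to $[0,1]$. If $\rho+\gamma<1$, then by (\ref{dens}) and Hoeffding's inequality the pair $(\eta,\xi^+_0)$ satisfies (\ref{hyp}), with $a=\rho+\gamma/3$, $b=\rho+2\gamma/3$ and $r=r'=\theta\sqrt t$, with probability tending to one. Hence $\Pb(\eta_t(x)>\xi_t^+(x))\to0$. For $\rho+\gamma\ge1$ this is trivial. Similarly, $\Pb(\eta_t(x)<\xi_t^-(x))\to0$. Thus $\limsup\Pb(\eta_t(x)\ne\xi_t(x))\le2\gamma$, and $\gamma$ is arbitrary. The statement on invariant measures follows by dominated convergence.
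\end{proof}

We finish with an application to hydrodynamics. Let $u(t,y)$ be the entropy solution of
$$
u_t+m\cdot\nabla\varphi(u)=0,\qquad u(0,\cdot)=u_0,
$$
defined by the Lax--Oleinik formula on each line parallel to $m$. Suppose that the walk with kernel $p$ is irreducible and that $u_0:\R^d\to[0,1]$ is continuous. Landim \cite{Lan} proved that if $\xi_0^n$ has the product law with densities $u_0(x/n)$, then the law of $\tau_{\lfloor ny\rfloor}\xi^n_{nt}$ tends to $\nu_{u(t,y)}$ at each continuity point $(t,y)$ of $u$. The product structure turns out to be unnecessary.

\begin{theorem}\label{thLE}
Let the walk with kernel $p$ be irreducible, and let $u_0$ be uniformly continuous, with values in a compact subset of $(0,1)$. Assume that deterministic configurations $\eta^n$ satisfy
$$
\sup_x|\av{\eta^n}_{x+B_{r_n}}-u_0(x/n)|\to0\qquad\mbox{for some } r_n=o(\sqrt n).
$$
Then the law of $\tau_{\lfloor ny\rfloor}\eta^n_{nt}$ tends to $\nu_{u(t,y)}$ at each continuity point $(t,y)$ of $u$ with $t>0$.
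\end{theorem}

\begin{proof}
For small $\gamma>0$, let $\xi_0^\pm$ have product laws with densities $u_0(x/n)\pm\gamma$. Choose $s\in(0,t)$ so small that $u_0$ varies by less than $\gamma/8$ on balls of radius $(C_0+2)s$. We apply Theorem~\ref{thM} at time $ns$ around finitely many centers, checking (\ref{hyp}) for $\xi_0^\pm$ by Hoeffding's inequality. With probability tending to one, $\xi^-_{ns}\le\eta^n_{ns}\le\xi^+_{ns}$ within distance $(C_1t+1)n$ of $ny$. By (P1) and (P3), the same order holds at time $nt$ in any fixed neighborhood of $\lfloor ny\rfloor$, again with probability tending to one.

The entropy solutions with data $u_0\pm\gamma$ are $u(t,y\pm2\gamma tm)\pm\gamma$. For all but countably many $\gamma$, the extremum in the Lax--Oleinik formula at $(t,y\pm2\gamma tm)$ is attained at a single point. As $u_0$ is continuous, these are then continuity points of $u$. For such $\gamma$ and an increasing cylinder function $f$, the result of \cite{Lan} places all limit points of $\E f(\tau_{\lfloor ny\rfloor}\eta^n_{nt})$ between the integrals of $f$ with respect to the Bernoulli measures of densities $u(t,y\pm2\gamma tm)\pm\gamma$. Letting $\gamma\to0$, we obtain the assertion.
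\end{proof}

\section{Acknowledgements}\label{ack}
Besides \cite{Pan}, this paper borrows the following ideas. The expression in (\ref{tartar}) comes from Tartar's commutation relation \cite{Ta}. A related interaction functional was used for exclusion by Varadhan \cite{Var}, and compensated compactness was applied to particle systems with added viscosity by Fritz and T\'oth \cite{FT}. Coupling with equilibrium processes, as a microscopic form of Kruzhkov's entropies, is taken from \cite{Rez}.

Lemmas~\ref{ent} and~\ref{cons} adapt the entropy method of \cite{GPV} and the variance bound of \cite{KV}. Estimates in nested boxes, as in Lemma~\ref{tail}, appear for reversible dynamics in \cite{Fr,JLQY}. The iteration over levels and scales is that of De Giorgi, which Silvestre \cite{Sil} applied to conservation laws. Domination after a small increase of density was obtained for the one-dimensional symmetric process in \cite{BT}.

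\end{document}
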